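\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\om}{\omega}
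\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Rict}{\mathrm{Ric}^{(2)}}

\title[Positivity without a background metric]{Positive Hermitian--Yang--Mills tensors without a background metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold is projective and rationally connected if and only if it carries a Hermitian metric $\om$ with positive second Chern--Ricci curvature:
$$\Lambda_\om\left(\sq R^{\om}\right)>0.$$
This is the counterpart, for rationally connected manifolds, of Yau's characterization of Fano manifolds. We also prove that a holomorphic vector bundle $E$ over an arbitrary compact complex manifold is uniformly RC-positive if and only if, for some Gauduchon metric $\om$,
$$\deg_\om(\cF)<\deg_\om(E)$$
for every coherent subsheaf $\cF\subset E$ of smaller rank. As applications, we obtain a numerical criterion for uniform RC-positivity over projective manifolds, and we prove K.-R.~Wu's uniform RC-positivity analogue of the Griffiths conjecture over compact K\"ahler manifolds.
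\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Wang, Yang and Yau \cite{WYY26} introduced the equation
\begin{equation}\label{PHYM}
\Lambda_\om\left(\sq R^h\right)=P
\end{equation}
as a version of the Calabi conjecture for vector bundles. Xiong, Yang and Yau \cite{XYY26} then determined when it can be solved for every positive $P$. The equation involves two metrics: the unknown $h$ on the bundle, and a background metric $\om$ that serves only to take a trace.

The questions behind \eqref{PHYM} involve one metric. The Ricci curvature of a metric is traced by that same metric. RC-positivity, which is the stated motivation of \cite{XYY26}, does not refer to any metric on the base. In this paper we eliminate the background metric in both of these senses.

We start from two known results. The first is a consequence of Yau's solution of the Calabi conjecture \cite{Yau78}.

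\begin{theorem}\label{thmYau}
A compact complex manifold is Fano if and only if it admits a K\"ahler metric with positive Ricci curvature.
\end{theorem}

\noindent The second is due to Li, Zhang and Zhang \cite{LZZ25}. It was refined in \cite[Theorem~1.1 and Corollary~1.2]{XYY26}, where the tensor is prescribed.

\begin{theorem}\label{thmHYM}
Let $E$ be a holomorphic vector bundle over a compact Gauduchon manifold $(M,\om)$. Then $E$ has a Hermitian metric $h$ with $\Lambda_\om\left(\sq R^h\right)>0$ if and only if
\begin{equation}\label{slope}
\deg_\om(\cF)<\deg_\om(E)\quad\text{for every coherent }\cF\subset E\text{ with }\rk\cF<\rk E.
\end{equation}
\end{theorem}

Take $E=T^{1,0}M$, and let $h$ be the metric $g$ associated with $\om$. The left side of \eqref{PHYM} becomes the \emph{second Chern--Ricci curvature}
\begin{equation}
\Rict(\om)=\Lambda_\om\left(\sq R^g\right),\qquad \Rict(\om)_{k\bar\ell}=g^{i\bar j}R_{i\bar jk\bar\ell}.
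\end{equation}
It equals the Ricci curvature when $\om$ is K\"ahler. It is the tensor that appears in the Bochner formula for holomorphic tensors \cite{KW70}, and it is the leading term of the Hermitian curvature flow \cite{ST11}.

Yang proved that a compact K\"ahler manifold carrying a Hermitian metric with $\Rict(\om)>0$ is projective and rationally connected \cite[Corollary~1.5]{Yang18}. In the other direction, a rationally connected manifold carries a \emph{pair} of metrics with $\Lambda_\om\left(\sq R^h\right)>0$; see \cite[Theorem~1.7]{LZZ25} and \cite[Corollary~1.5]{XYY26}. Our first main result is the converse of Yang's theorem with a single metric.

\begin{thm}\label{main1}
Let $M$ be a compact K\"ahler manifold. The following are equivalent:
\begin{enumerate}
\item $M$ is projective and rationally connected;
\item $M$ admits a Hermitian metric $\om$ with $\Rict(\om)>0$.
\end{enumerate}
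\end{thm}

\noindent Thus, when the metric in Theorem \ref{thmYau} is allowed to be Hermitian, the K\"ahler manifolds that occur are exactly the rationally connected ones. In particular, for compact K\"ahler manifolds the existence of a Hermitian metric with $\Rict>0$ is a bimeromorphic invariant. The existence statement needs no K\"ahler hypothesis.

\begin{thm}\label{main2}
Let $M$ be a compact complex manifold of dimension at least two that contains a smooth rational curve with ample normal bundle. Then $M$ admits a Hermitian metric $\om$ with $\Rict(\om)>0$.
\end{thm}

It is natural to try to prove this by finding a fixed point of the map $\om\mapsto h$ defined by \eqref{PHYM}. The next result shows that a fixed point need not exist, even on a Fano manifold and even up to scale. So, once the two metrics are identified, one can no longer prescribe an arbitrary positive tensor.

\begin{prop}\label{nonexistence}
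Let $g_1,g_2$ be the pullbacks to $\PP^1\times\PP^1$, under the two projections, of the Fubini--Study metric normalized to equal its Ricci tensor. Let $b_1,b_2>0$. Then $\Rict(\om)=b_1g_1+b_2g_2$ has a solution $\om$ if and only if $b_1=b_2=1$.
\end{prop}

We outline the proof of Theorem \ref{main2}. A conformal change adds a multiple $(\Delta_\om f)g$ of the metric to $\Rict(\om)$, so it suffices to find a metric and a function that together satisfy one scalar inequality. On the total space of the normal bundle, holomorphic vector fields define an explicit metric with $\Rict>0$. Because the normal bundle is ample, this metric has an exhaustion function $\varphi$ with $\Delta_\om\varphi\leq-c\varphi$ near infinity. Deformation to the normal cone carries a large compact piece of the model into $M$.

The main step is to extend the metric from this piece to the rest of $M$, about which nothing is assumed. We stretch the metric across a level set of $\varphi$. The curvature lost by stretching grows polynomially with the stretching factor, while the admissible slope of $f$ grows exponentially. A sufficiently steep $f$ can then be joined to a solution of the scalar inequality on the rest of $M$.

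\vskip .5\baselineskip

Following Yang \cite{Yang20}, a Hermitian holomorphic vector bundle $(E,h)$ is \emph{uniformly RC-positive} if at every $x\in M$ there is $u\in T^{1,0}_xM$ such that
\begin{equation}
R^h(u,\bar u,v,\bar v)>0\qquad\text{for all nonzero }v\in E_x.
\end{equation}
We say that $E$ is uniformly RC-positive if it admits such a metric. Over a curve this is Griffiths positivity. In higher dimensions it is the limiting case of $\Lambda_\om\left(\sq R^h\right)>0$ in which $\om^{-1}$ has rank one. Our second main result identifies its algebraic meaning.

\begin{thm}\label{main3}
Let $E$ be a holomorphic vector bundle over a compact complex manifold $M$. The following are equivalent:
\begin{enumerate}
\item condition \eqref{slope} holds for some Gauduchon metric $\om$;
\item $\Lambda_\om\left(\sq R^h\right)>0$ for some Hermitian metrics $\om$ on $M$ and $h$ on $E$;
\item $E$ is uniformly RC-positive.
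\end{enumerate}
Moreover, every metric $h$ as in $(2)$ is a $C^0$ limit of uniformly RC-positive metrics.
\end{thm}

\noindent The new implication is $(2)\Rightarrow(3)$. For line bundles it is elementary, and the theorem is contained in \cite{Yang19}. Qing, Sun and Zhou \cite{QSZ26} recently proved $(3)$ for the tangent bundle of a rationally connected manifold, using a family of very free rational curves.

A general $M$ contains no curves. We use curves in an abelian variety instead, and transfer the result to $M$ as a rapidly oscillating perturbation of $h$. The word ``uniformly'' cannot be removed from $(3)$, since the tangent bundle of the Fermat quartic surface is RC-positive but violates $(1)$; see \cite{QSZ26} and also \cite{CW26}.

On projective manifolds, Theorem \ref{main3} gives a criterion in terms of intersection numbers alone.

\begin{cor}\label{cor1}
A holomorphic vector bundle $E$ over a projective manifold is uniformly RC-positive if and only if there is a class $\alpha$ in the interior of the cone of movable curves such that $c_1(\cQ)\cdot\alpha>0$ for every nonzero torsion-free quotient $\cQ$ of $E$. In particular, ample vector bundles are uniformly RC-positive.
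\end{cor}

\noindent By contrast, Du and Xie \cite{DX26} have shown that ample bundles need not be Griffiths positive, which disproves the Griffiths conjecture.

Yang \cite[Question~7.11]{Yang18} proposed an RC-positivity analogue of that conjecture, and Wu \cite{Wu26} formulated its uniform version. Call $E$ \emph{uniformly weakly RC-positive} if the tautological line bundle $\cO_E(1)$ over $\PP(E^*)$ has a metric whose curvature has the following two properties. It is positive on the fibers. For each $x\in M$ there is $u\in T^{1,0}_xM$ such that it is positive on every lift of $u$, at every point over $x$. Wu's conjecture is that such a bundle is uniformly RC-positive.

\begin{cor}\label{cor2}
Over a compact K\"ahler manifold, every uniformly weakly RC-positive vector bundle is uniformly RC-positive.
\end{cor}

\noindent Theorem \ref{main3} also applies where no curves are known to exist.

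\begin{cor}\label{cor3}
Let $M$ be a minimal surface of class $\mathrm{VII}$ with $b_2(M)>0$ that carries no holomorphic foliation. Then $T^{1,0}M$ is uniformly RC-positive.
\end{cor}

\begin{remark}
We do not know whether every non-K\"ahler manifold whose tangent bundle satisfies \eqref{slope} admits a metric with $\Rict>0$. Our construction of such metrics uses a rational curve.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. Metrics defined by holomorphic vector fields are classical, and were studied in connection with the Hermitian curvature flow by Ustinovskiy \cite{Ust20}. The scalar equation in Step 2 of Proposition \ref{cell} is adapted from \cite[Lemma~3.1]{QSZ26}. The oscillating perturbation in Theorem \ref{approx} is in the spirit of convex integration \cite{Gro86}.
\end{remark}

\section{Background materials}

All manifolds are connected, and all metrics are smooth. Let $\om=\sq g_{i\bar j}dz^i\wedge d\bar z^j$ be a Hermitian metric on a complex manifold of dimension $n$. For a real function $f$ and a $(1,0)$-vector $u$, we write
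$$\p\bp f(u,\bar u)=f_{i\bar j}u^i\bar u^j,\qquad \Delta_\om f=g^{i\bar j}f_{i\bar j},\qquad |\p f|^2_\om=g^{i\bar j}f_if_{\bar j}.$$
The metric is \emph{Gauduchon} if $\p\bp\om^{n-1}=0$. On a compact manifold, every Hermitian metric is conformal to a Gauduchon metric \cite{Gau84}. For such a metric, $\deg_\om(\cF)=2\pi n\int_Mc_1^{\mathrm{BC}}(\cF)\wedge\om^{n-1}$.

In a holomorphic frame, the Chern curvature of $(E,h)$ is
\begin{equation}\label{curv}
R^h_{i\bar j\alpha\bar\beta}=-\p_i\p_{\bar j}h_{\alpha\bar\beta}+h^{\gamma\bar\delta}\,\p_ih_{\alpha\bar\delta}\,\p_{\bar j}h_{\gamma\bar\beta}.
\end{equation}
We regard $R^h(u,\bar u)$ and $\Lambda_\om\left(\sq R^h\right)=g^{i\bar j}R^h_{i\bar j}$ as Hermitian forms on $E$. From \eqref{curv},
\begin{equation}\label{conf}
R^{e^{-f}h}=e^{-f}\left(R^h+\p\bp f\otimes h\right).
\end{equation}
Let $\lambda_\om$ denote the smallest eigenvalue of $\Rict(\om)$ with respect to $g$. It is a continuous function.

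\begin{lemma}\label{conformal}
If $\lambda_\om+\Delta_\om f>0$, then $\Rict(e^{-f}\om)>0$.
\end{lemma}

\begin{proof}
Taking the trace of \eqref{conf} with respect to $e^{-f}\om$ gives
$\Rict(e^{-f}\om)=\Rict(\om)+(\Delta_\om f)g$.
\end{proof}

\begin{lemma}\label{poisson}
Let $(M,\om)$ be a compact Hermitian manifold.
\begin{enumerate}
\item There is a smooth positive volume form $dV$ such that $\int_M\Delta_\om\psi\,dV=0$ for all smooth $\psi$. For any such $dV$, the equation $\Delta_\om\psi=F$ has a smooth solution whenever $F$ is smooth and $\int_MF\,dV=0$.
\item For every nonempty open set $V\subset M$, there is a smooth function $\psi$ with $\lambda_\om+\Delta_\om\psi>0$ on $M\setminus V$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e^\phi\om$ is Gauduchon, take $dV=e^{(n-1)\phi}\om^n$. The operator $\Delta_\om$ is elliptic of index zero. Its kernel consists of the constants, by the maximum principle, so its image has codimension one. This proves (1). For (2), start with a constant larger than $\max|\lambda_\om|$, and change it inside $V$ to a smooth function $F$ of integral zero. Then apply (1).
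\end{proof}

We shall use the following two notions for a metric $\om$ and a smooth real function $t$.

\begin{defn}
At a point where $\p t\neq0$, let $\nu$ be a unit $(1,0)$-vector orthogonal to $\ker\p t$. We set
\begin{equation}
\tau_\om(t)=\Delta_\om t-\p\bp t(\nu,\bar\nu).
\end{equation}
This is the trace of the Levi form of the level set of $t$.
\end{defn}

\begin{defn}
The pair $(\om,t)$ is \emph{$A$-bounded at $x$} if there are holomorphic coordinates near $x$ in which the following hold at the point $x$:
\begin{enumerate}
\item $A^{-1}\Id\leq(g_{i\bar j})\leq A\,\Id$;
\item the partial derivatives of $g_{i\bar j}$ of orders one and two, and those of $t$ of orders one, two and three, have modulus at most $A$.
\end{enumerate}
\end{defn}

\section{A model metric on the normal bundle}

Let $n\geq2$, and let $a_1,\dots,a_{n-1}$ be positive integers. In this section $N$ is the total space of $\bigoplus_j\cO_{\PP^1}(a_j)$. It is the quotient of $(\C^2\setminus\{0\})\times\C^{n-1}$ by
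$$(x_0,x_1,W_1,\dots,W_{n-1})\sim(sx_0,sx_1,s^{a_1}W_1,\dots,s^{a_{n-1}}W_{n-1}),\qquad s\in\C^*.$$
The group $U(2)$ acts on $N$ through $(x_0,x_1)$, and it acts transitively on the base. Over $\{x_0\neq0\}$ we use the coordinates $z=x_1/x_0$ and $w_j=W_j/x_0^{a_j}$. We write $\p_j=\p/\p w_j$ and $D=\sum_ja_jw_j\p_j$.

Let $\{V_\mu\}$ be the finite family of holomorphic vector fields on $N$ induced by
$$x_k\frac{\p}{\p x_\ell}\quad(k,\ell\in\{0,1\}),\qquad
\binom{a_j}{\ell}^{1/2}x_0^{a_j-\ell}x_1^\ell\frac{\p}{\p W_j}\quad(0\leq\ell\leq a_j),\qquad
W_j\frac{\p}{\p W_j}.$$
In coordinates they are, up to sign,
\begin{equation}\label{fields}
\p_z,\quad z\p_z,\quad z\p_z+D,\quad z(z\p_z+D),\qquad \binom{a_j}{\ell}^{1/2}z^\ell\p_j,\qquad w_j\p_j.
\end{equation}
The group $U(2)$ transforms this family by unitary matrices, so $\sum_\mu V_\mu\otimes\overline{V_\mu}$ is invariant. Along $z=0$,
\begin{equation}\label{inverse}
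\sum_\mu V_\mu\otimes\overline{V_\mu}=\p_z\otimes\overline{\p_z}+D\otimes\overline D+\sum_j\left(1+|w_j|^2\right)\p_j\otimes\overline{\p_j}.
\end{equation}
This tensor is positive definite. Hence there is a $U(2)$-invariant Hermitian metric $\om$ on $N$ whose dual norm is
\begin{equation}
|\xi|^2=\sum_\mu|\xi(V_\mu)|^2,\qquad \xi\in T^{*1,0}N.
\end{equation}
By invariance, it is enough to make pointwise computations at points with $z=0$.

\begin{prop}\label{modelpositive}
The metric $\om$ satisfies $\Rict(\om)>0$ on $N$.
\end{prop}

\begin{proof}
Let $x$ be a point with $z=0$, and let $0\neq v\in T_x^{1,0}N$. Choose a local holomorphic $1$-form $\xi$ such that $\xi(x)$ is metrically dual to $v$ and the Chern covariant derivative of $\xi$ vanishes at $x$. The Bochner formula at $x$ gives
$$\Rict(\om)(v,\bar v)=\Delta_\om|\xi|^2=\sum_\mu\left|\p\big(\xi(V_\mu)\big)\right|^2_\om\geq0.$$
Suppose that equality holds. Then every holomorphic function $\xi(V_\mu)$ has zero differential at $x$. By \eqref{fields}, this applies to $\xi(\p_z)$ and to $z\,\xi(\p_z)$, so $\xi(\p_z)$ vanishes at $x$. Since $a_j\geq1$, it also applies to $\xi(\p_j)$ and to $z\,\xi(\p_j)$, so $\xi(\p_j)$ vanishes at $x$. Thus $\xi(x)=0$, which contradicts $v\neq0$.
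\end{proof}

Put $\gamma=1/(4\max_ja_j)$, and define the invariant functions
\begin{equation}
r_j=\frac{|w_j|^2}{(1+|z|^2)^{a_j}},\qquad \varphi_j=(1+r_j)^\gamma,\qquad\varphi=\sum_j\varphi_j.
\end{equation}
The function $\varphi$ is a smooth positive exhaustion of $N$.

\begin{prop}\label{model}
There are positive constants $c,\delta,A$ and $R_0>\min\varphi$ with the following properties.
\begin{enumerate}
\item On $\{\varphi\geq R_0\}$, the function $t=\log\varphi$ satisfies
$$\p t\neq0,\qquad\Delta_\om t+|\p t|_\om^2\leq-3c,\qquad\tau_\om(t)\leq-3c.$$
\item $\lambda_\om-\delta\Delta_\om\varphi>0$ on $N$.
\item The pair $(\om,\log\varphi)$ is $A$-bounded at every point of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Along $z=0$ we have $(\varphi_j)_z=0$, $(\varphi_j)_{z\bar w_j}=0$, and
\begin{equation}\label{hess}
(\varphi_j)_{z\bar z}=-\gamma a_jr_j(1+r_j)^{\gamma-1},\qquad
(\varphi_j)_{w_j\bar w_j}=\gamma(1+\gamma r_j)(1+r_j)^{\gamma-2}.
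\end{equation}
Together with \eqref{inverse}, this gives
$$\frac{\Delta_\om\varphi_j}{\varphi_j}=\gamma\,\frac{(1+\gamma r_j)\left(1+(1+a_j^2)r_j\right)-a_jr_j(1+r_j)}{(1+r_j)^2}.$$
As $r_j\to\infty$, the right side tends to $\gamma\left(\gamma(1+a_j^2)-a_j\right)\leq-\gamma/2$. Hence $\Delta_\om\varphi\leq-\frac\gamma4\varphi+C$ on $N$ for some constant $C$. Set $c=\gamma/24$, and choose $R_0>\min\varphi$ so large that
\begin{equation}\label{lyap}
\Delta_\om t+|\p t|_\om^2=\frac{\Delta_\om\varphi}{\varphi}\leq-3c\qquad\text{on }\{\varphi\geq R_0\}.
\end{equation}
On this set some $w_j$ is nonzero, so $\p t\neq0$.

Along $z=0$, the vector $\p_z$ lies in $\ker\p t$, and it is orthogonal to the fiber by \eqref{inverse}. Thus $\nu$ is tangent to the fiber, and $\p\bp\varphi(\nu,\bar\nu)\geq0$ by \eqref{hess}. It follows that $\p\bp t(\nu,\bar\nu)\geq-|\p t|_\om^2$. Therefore $\tau_\om(t)\leq\Delta_\om t+|\p t|_\om^2\leq-3c$.

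(2) Proposition \ref{modelpositive} says that $\lambda_\om>0$. On the compact set $\{\varphi\leq R_0\}$, the inequality therefore holds for small $\delta$. Outside this set it holds for every $\delta>0$, by \eqref{lyap}.

(3) Let $x$ have coordinates $z=0$ and $w_j=w_j^0$. Put
$$\rho_j=\left(1+|w_j^0|^2\right)^{1/2},\qquad b_j=w_j^0/\rho_j,\qquad\zeta_j=(w_j-w_j^0)/\rho_j,$$
so that $|b_j|^2+\rho_j^{-2}=1$. In the coordinates $(z,\zeta)$,
$$\p_j=\rho_j^{-1}\frac{\p}{\p\zeta_j},\qquad w_j\p_j=(b_j+\zeta_j)\frac{\p}{\p\zeta_j}.$$
By \eqref{fields}, the entries of the inverse matrix of $g$ are polynomials in the coordinates and their conjugates, with degrees and coefficients bounded independently of $x$. By \eqref{inverse}, this matrix is at least $\Id$ at $x$. The required bounds on $g$ follow.

Furthermore,
$$\varphi_j=\varphi_j(x)\left(\rho_j^{-2}+|b_j+\zeta_j|^2(1+|z|^2)^{-a_j}\right)^\gamma.$$
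The expression in parentheses equals $1$ at $x$, and its derivatives of order at most three at $x$ are bounded independently of $x$. So the corresponding derivatives of $\varphi$ are bounded by a fixed multiple of $\varphi(x)$. This gives the bounds on $\log\varphi$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

We first prove an extension theorem. Its essential feature is that the constant $B$ does not depend on the ambient manifold.

\begin{thm}\label{extension}
Given $n$, $c>0$ and $A\geq1$, there is a constant $B=B(n,c,A)>0$ with the following property. Let $M$ be a compact complex manifold of dimension $n$. Let $\om$ be a Hermitian metric and $t$ a smooth real function on an open subset $U\subset M$, such that $\{t\leq3\}$ is compact and $\{t<0\}$ is nonempty. Assume that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item on $\{0\leq t\leq3\}$ we have $\p t\neq0$, $\ \Delta_\om t+|\p t|_\om^2\leq-2c\ $ and $\ \tau_\om(t)\leq-2c$;
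\item $(\om,t)$ is $A$-bounded at every point of $\{0\leq t\leq3\}$;
\item for some constant $\beta\geq B$, we have $\lambda_\om-\beta\Delta_\om(e^t)>0$ on $\{t\leq0\}$.
\end{enumerate}
Then $M$ admits a Hermitian metric with positive second Chern--Ricci curvature.
\end{thm}

\begin{proof}
The constants $C_1,C_2,C_3$ below depend only on $n$ and $A$.

\vskip .3\baselineskip
\noindent\emph{Step 1. Stretching the metric.} Let $m\geq0$ be a smooth function on $\R$ with compact support in $(0,1)$. Define
\begin{equation}
\om_m=\om+m(t)\sq\,\p t\wedge\bp t,\qquad s(y)=\beta\exp\left(y+c\int_0^ym\right).
\end{equation}
Let $F$ be the function on $\R$ with $F'=-s$ and $F(0)=-\beta$. On $\{t\leq0\}$ we have $\om_m=\om$ and $F(t)=-\beta e^t$.

On $\{0\leq t\leq3\}$, put
$$b=\frac{m|\p t|_\om^2}{1+m|\p t|_\om^2}\in[0,1).$$
The inverse of $\om_m$ is the inverse of $\om$ minus $b\,\nu\otimes\bar\nu$. Hence
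$$\Delta_{\om_m}t=(1-b)\Delta_\om t+b\,\tau_\om(t),\qquad|\p t|^2_{\om_m}=(1-b)|\p t|_\om^2,\qquad m|\p t|^2_{\om_m}=b.$$
Since $s'=(1+cm)s$, assumption (a) gives
\begin{equation}\label{gain}
\begin{aligned}
\Delta_{\om_m}F(t)&=-s\left[\Delta_{\om_m}t+(1+cm)|\p t|^2_{\om_m}\right]\\
&=-s\left[(1-b)\left(\Delta_\om t+|\p t|_\om^2\right)+b\,\tau_\om(t)+cb\right]\geq cs.
\end{aligned}
\end{equation}

Next we bound the curvature. Let $Q=1+m+|m'|+|m''|$. In the coordinates provided by (b), the first and second derivatives of the coefficients of $\om_m$ are bounded by $C_1Q(t)$. The inverse matrix is at most $A\,\Id$, because $\om_m\geq\om$. By \eqref{curv},
\begin{equation}\label{loss}
\lambda_{\om_m}\geq-C_2\,Q(t)^2\qquad\text{on }\{0\leq t\leq3\}.
\end{equation}

\vskip .3\baselineskip
\noindent\emph{Step 2. The choice of $m$.} Fix a smooth function $\chi:\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For $0<\sigma\leq1/4$, set
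$$m(y)=\frac{\chi(8y)\,\chi\big((1-y)/\sigma\big)}{(1-y)^2}\quad\text{for }y<1,\qquad m(y)=0\quad\text{for }y\geq1.$$
This function is supported in $[1/8,1-\sigma]$, and it equals $(1-y)^{-2}$ on $[1/4,1-2\sigma]$. The derivatives of the second cutoff are supported where $\sigma^{-1}\leq2/(1-y)$. Consequently, for $0\leq y\leq1-\sigma$,
\begin{equation}\label{mbounds}
Q(y)\leq\frac{C_3}{(1-y)^4},\qquad\int_0^ym\geq\frac{1}{2(1-y)}-2,
\end{equation}
with $C_3$ independent of $\sigma$. For $y\geq1-\sigma$ we have $Q(y)=1$ and $s(y)\geq\beta$.

Choose $B$ so large that $cB>C_2$ and
$$cB\exp\left(\frac{c}{2(1-y)}-2c\right)>\frac{C_2C_3^2}{(1-y)^8}\qquad\text{for all }0\leq y<1.$$
This is possible because the exponential dominates the power as $y\to1$. It follows from \eqref{gain}, \eqref{loss}, \eqref{mbounds} and (c) that, for \emph{every} $\sigma$,
\begin{equation}\label{inner}
\lambda_{\om_m}+\Delta_{\om_m}F(t)>0\qquad\text{on }\{t\leq3\}.
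\end{equation}
Applying \eqref{mbounds} at $y=1-\sigma$, we also obtain
\begin{equation}\label{steep}
F(1)-F(3)\geq2\beta\exp\left(\frac{c}{2\sigma}-2c\right)\longrightarrow\infty\qquad\text{as }\sigma\to0.
\end{equation}

\vskip .3\baselineskip
\noindent\emph{Step 3. Gluing.} Choose a Hermitian metric $\om_0$ on $M$ that equals $\om$ near the compact set $\{t\leq3\}$. By Lemma \ref{poisson}(2), there is a smooth function $\psi$ on $M$ with
\begin{equation}\label{outer}
\lambda_{\om_0}+\Delta_{\om_0}\psi>0\qquad\text{on }M\setminus\{t<0\}.
\end{equation}
Neither $\om_0$ nor $\psi$ depends on $\sigma$. By \eqref{steep}, we can fix $\sigma$ and add a constant to $F$ so that
\begin{equation}\label{cross}
F(1)\geq\max\psi+2,\qquad F(3)\leq\min\psi-2.
\end{equation}
Let $\tilde\om=\om_0+m(t)\sq\,\p t\wedge\bp t$, where the second term is extended by zero to $M$. This metric equals $\om_m$ near $\{t\leq3\}$, and it equals $\om_0$ near $M\setminus\{t<1\}$.

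Let $G(y_1,y_2)$ be a regularized maximum \cite[Chapter~I, \S5]{Dem}. Thus $G$ is smooth and convex, its two partial derivatives $G_1,G_2$ are nonnegative with sum $1$, and $G=\max(y_1,y_2)$ when $|y_1-y_2|\geq1$. Define
$$f=\begin{cases}F(t)&\text{on }\{t\leq1\},\\ G(F(t),\psi)&\text{on }\{1\leq t\leq3\},\\ \psi&\text{on }M\setminus\{t<3\}.\end{cases}$$
By \eqref{cross}, $f$ is a smooth function on $M$. On $\{1\leq t\leq3\}$, convexity gives
$$\Delta_{\tilde\om}f\geq G_1\,\Delta_{\tilde\om}F(t)+G_2\,\Delta_{\tilde\om}\psi.$$
Hence \eqref{inner} and \eqref{outer} imply $\lambda_{\tilde\om}+\Delta_{\tilde\om}f>0$ on all of $M$. By Lemma \ref{conformal}, $e^{-f}\tilde\om$ is the required metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $C\subset M$ be the given curve. Its normal bundle splits as $\bigoplus_j\cO_{\PP^1}(a_j)$ with all $a_j\geq1$. Let $N$ be its total space, and let $\om,\varphi,c,\delta,A,R_0$ be as in Proposition \ref{model}. Fix $R\geq R_0$ so large that
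$$\beta:=\delta R\geq B(n,c,2A),$$
and put $t=\log(\varphi/R)$. Then $\beta e^t=\delta\varphi$. Thus $(\om,t)$ satisfies (a), (b) and (c) of Theorem \ref{extension} on $N$, with $3c$ in place of $2c$ in (a).

Let $\pi:\cM\to\C$ be the deformation to the normal cone \cite[Chapter~5]{Ful98}. Here $\cM$ is obtained by blowing up $M\times\C$ along $C\times\{0\}$ and removing the strict transform of $M\times\{0\}$. If $(z,w)$ are coordinates on $M$ with $C=\{w=0\}$, and $\eps$ is the coordinate on $\C$, then $(z,w/\eps,\eps)$ are coordinates on $\cM$. So $\pi$ is a holomorphic submersion. Its fibers are $M_\eps\cong M$ for $\eps\neq0$, and $M_0=N$.

By a partition of unity, extend $t$ to a smooth function on $\cM$, and extend $\om$ to a Hermitian metric on the relative tangent bundle. Let $W\Subset\cM$ be an open set containing the compact set $N\cap\{t\leq3\}$, and put $U_\eps=W\cap M_\eps$. Since $t>3$ on $\p W\cap N$, the same holds on $\p W\cap M_\eps$ for small $\eps$. Hence $U_\eps\cap\{t\leq3\}$ is compact. Since $\pi$ is open and $R>\min\varphi$, the set $U_\eps\cap\{t<0\}$ is nonempty for small $\eps$.

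As $\eps\to0$, the sets $U_\eps\cap\{t\leq0\}$ and $U_\eps\cap\{0\leq t\leq3\}$ enter any given neighborhoods of the corresponding compact subsets of $N$. The quantities in (a) and (c), computed along the fibers of $\pi$, are continuous near these compact sets. So (a) and (c) hold on $U_\eps$ for small $\eps$.

Holomorphic coordinates at a point of $N$ extend to holomorphic functions near that point in $\cM$, and these restrict to coordinates on the nearby fibers. By continuity and compactness, (b) holds on $U_\eps$ with the constant $2A$ for small $\eps$. Theorem \ref{extension} now applies to $U_\eps\subset M_\eps\cong M$ for a small $\eps\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The implication $(2)\Rightarrow(1)$ is \cite[Corollary~1.5]{Yang18}. Conversely, let $M$ be projective and rationally connected of dimension $n$. If $n=1$, take the Fubini--Study metric. If $n\geq2$, it suffices by Theorem \ref{main2} to find a smooth rational curve with ample normal bundle.

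For $n\geq3$, there is an embedding $\iota:\PP^1\to M$ with $\iota^*T^{1,0}M$ ample \cite[Chapter~IV, Theorem~3.9]{Kol96}. Its normal bundle is a quotient of this bundle, hence ample.

For $n=2$, the surface $M$ is rational, so it has a birational morphism to $\PP^2$ or to a Hirzebruch surface. Each of these has a very ample linear system whose general member is a smooth rational curve. A general member avoids the finitely many points over which the morphism is not an isomorphism. It therefore lifts to a smooth rational curve of positive self-intersection in $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonexistence}]
If $b_1=b_2=1$, the product metric is a solution. Conversely, suppose that $\Rict(\om)=P$, where $P=b_1g_1+b_2g_2$. Then $h=g$ solves \eqref{PHYM}. On a Fano manifold, \eqref{PHYM} has exactly one solution $h$ on the tangent bundle for each Hermitian metric $\om$ and each positive $P$ \cite[Theorem~1.4]{XYY26}.

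The holomorphic automorphism $\mathrm{diag}(1,-1)$ of the tangent bundle preserves $P$. By uniqueness it preserves $g$. Hence $g=e^{u_1}g_1+e^{u_2}g_2$ for smooth functions $u_1,u_2$ on $\PP^1\times\PP^1$. By \eqref{conf}, the equation becomes
$$1-e^{u_i}\Delta_\om u_i=b_i,\qquad i=1,2.$$
At a maximum of $u_i$ this gives $b_i\geq1$, and at a minimum it gives $b_i\leq1$.
\end{proof}

\section{Proof of Theorem \ref{main3}}

We first treat a model problem with constant coefficients. Let $T=\C^n/(\Z+\sq\,\Z)^n$, with its Haar probability measure. Let $\mathrm{Herm}_r$ be the space of Hermitian $r\times r$ matrices. In the next proposition, lengths of vectors are Euclidean.

\begin{prop}\label{cell}
Let $S=(S_{i\bar j})$ be a family of constant $r\times r$ matrices such that $S(u,\bar u)=S_{i\bar j}u^i\bar u^j\in\mathrm{Herm}_r$ for all $u\in\C^n$. Suppose that $g^{i\bar j}S_{i\bar j}>0$ for some positive-definite Hermitian matrix $g$. Then there are a smooth map $\Phi:T\to\mathrm{Herm}_r$ and a constant $\kappa>0$ such that, for every $y\in T$, some unit vector $u$ satisfies
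\begin{equation}
S(u,\bar u)+\p\bp\Phi(y)(u,\bar u)\geq\kappa\,\Id.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Positivity along a curve.} The hypothesis is open in $g$, so we may assume that $g$ has entries in $\mathbb Q[\sq]$. The constant K\"ahler form $\om_T$ defined by $g$ then has rational periods. Thus a positive multiple of $\om_T$ represents the first Chern class of a very ample line bundle. By Bertini's theorem, there is a smooth connected curve $C\subset T$ that is Poincar\'e dual to a positive multiple of $\om_T^{n-1}$. If $n=1$, we take $C=T$.

Let $d\sigma$ be the Euclidean area measure of $C$, normalized to have mass one. Let $u_p$ be a unit $(1,0)$-vector tangent to $C$ at $p$; its phase will not matter. The matrix
$$S_0=\int_CS(u_p,\bar u_p)\,d\sigma(p)$$
is a positive multiple of $\int_T\sq S_{i\bar j}dz^i\wedge d\bar z^j\wedge\om_T^{n-1}$, and hence of $g^{i\bar j}S_{i\bar j}$. So $S_0\geq3\kappa_0\Id$ for some $\kappa_0>0$.

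Since $C$ is connected, we can solve the Poisson equation
$$\p\bp\Phi_1(p)(u_p,\bar u_p)=S_0-S(u_p,\bar u_p)$$
for a smooth map $\Phi_1:C\to\mathrm{Herm}_r$. Extend $\Phi_1$ smoothly to $T$. For $y\in T$ and a unit vector $u$, let
$$\ell(y,u)=\text{the smallest eigenvalue of }\ S(u,\bar u)+\p\bp\Phi_1(y)(u,\bar u).$$
Then $\ell\geq-C_0$ for some $C_0>0$, and $\ell(p,u_p)\geq3\kappa_0$ for $p\in C$. By continuity, there is a neighborhood $V$ of $0$ in $T$ such that
\begin{equation}\label{tube}
\ell(p+b,u_p)\geq2\kappa_0\qquad\text{for all }p\in C,\ b\in V.
\end{equation}

\vskip .3\baselineskip
\noindent\emph{Step 2. Spreading the positivity over $T$.} Choose a smooth function $\rho\geq0$ of integral one with support in $V$. Put $\eps=\kappa_0/(nC_0)$, and define
$$\vartheta(y)=\int_C\rho(y-p)\,d\sigma(p),$$
$$L\psi(y)=\int_C\rho(y-p)\,\p\bp\psi(y)(u_p,\bar u_p)\,d\sigma(p)+\eps\sum_i\psi_{i\bar i}(y).$$
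The operator $L$ has smooth positive-definite coefficients, so it is the Laplacian of a Hermitian metric on $T$. We have $\int_T\vartheta=1$. By Stokes' theorem on $T$ and on each translate $C+b$,
$$\int_TL\psi=\int_T\rho(b)\left(\int_C\p\bp\psi(p+b)(u_p,\bar u_p)\,d\sigma(p)\right)db=0.$$
Lemma \ref{poisson}(1) therefore gives a smooth real function $\psi$ with $L\psi=2\kappa_0(1-\vartheta)$.

Set $\Phi=\Phi_1+\psi\,\Id$. The smallest eigenvalue of $S(u,\bar u)+\p\bp\Phi(y)(u,\bar u)$ is
$$\tilde\ell(y,u)=\ell(y,u)+\p\bp\psi(y)(u,\bar u).$$
Let $e_1,\dots,e_n$ be the standard basis of $\C^n$. By \eqref{tube},
$$\int_C\rho(y-p)\,\tilde\ell(y,u_p)\,d\sigma(p)+\eps\sum_i\tilde\ell(y,e_i)\geq2\kappa_0\vartheta(y)-n\eps C_0+L\psi(y)=\kappa_0.$$
The left side is the integral of $\tilde\ell(y,\cdot)$ against a positive measure of mass $\vartheta(y)+n\eps$ on the unit sphere. Hence some unit vector $u$ satisfies
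$$\tilde\ell(y,u)\geq\kappa:=\frac{\kappa_0}{\max\vartheta+n\eps}.\qedhere$$
\end{proof}

We now insert these periodic maps at a small scale. They have to be cut off along finitely many real hypersurfaces. The cutoff errors are absorbed by a conformal factor that is strongly convex across these hypersurfaces and almost plurisubharmonic everywhere.

\begin{thm}\label{approx}
Let $(E,h)$ be a Hermitian holomorphic vector bundle over a compact Hermitian manifold $(M,\om)$ with $\Lambda_\om\left(\sq R^h\right)>0$. Then $h$ is a $C^0$ limit of uniformly RC-positive metrics.
\end{thm}

\begin{proof}
From now on, lengths of tangent vectors are measured by $\om$.

\vskip .3\baselineskip
\noindent\emph{Step 1. Local data.} Near each point of $M$, choose holomorphic coordinates and a holomorphic frame of $E$. Apply Proposition \ref{cell} to the matrices of $R^h$ at that point. We regard the resulting $\Phi$ as a periodic map on $\C^n$ whose values are, through the frame, Hermitian forms on $E$. By continuity, the conclusion of the proposition persists at nearby points with a smaller constant.

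By compactness, we obtain finitely many charts $(U_k,z_k)$, periodic maps $\Phi_k$, smooth real functions $\rho_k$ on $M$, and a constant $\kappa>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The sets $\{\rho_k\leq0\}$ are closed coordinate balls in $U_k$, and $d\rho_k\neq0$ on $\{\rho_k=0\}$. The open sets $\{\rho_k<0\}$ cover $M$.
\item For all $x\in\{\rho_k\leq0\}$ and $y\in\C^n$, there is a unit vector $u\in T_x^{1,0}M$ such that
$$R^h(u,\bar u)+\p\bp\Phi_k(y)(u,\bar u)\geq\kappa h\qquad\text{on }E_x.$$
\end{enumerate}
Since the $\Phi_k$ are periodic, there is also a constant $C_1$ such that
\begin{equation}\label{lower}
R^h(u,\bar u)+\theta\,\p\bp\Phi_k(y)(u,\bar u)\geq-C_1h
\end{equation}
for all $k$, all $x\in\{\rho_k\leq0\}$, all $y$, all unit vectors $u$ at $x$, and all $\theta\in[0,1]$.

\vskip .3\baselineskip
\noindent\emph{Step 2. The conformal factor.} Let $a>0$ be so small that $a\sum_k|\p\bp\rho_k(u,\bar u)|\leq\kappa/2$ for all unit vectors $u$. For $0<\eta\leq1$, put
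$$f=a\sum_k\sqrt{\rho_k^2+\eta^2}.$$
The function $s\mapsto\sqrt{s^2+\eta^2}$ is convex, and its derivative has modulus at most $1$. Its second derivative is at least $1/(3\eta)$ for $|s|\leq\eta$. Consequently
\begin{equation}\label{almostpsh}
\p\bp f(u,\bar u)\geq-\kappa/2\qquad\text{for all unit vectors }u.
\end{equation}
Moreover, at a point where $|\rho_k|\leq\eta$, some unit vector $u$ satisfies
$$\p\bp f(u,\bar u)\geq\frac{a\,|\p\rho_k|_\om^2}{3\eta}-\frac\kappa2.$$
By (i), $|\p\rho_k|_\om$ has a positive lower bound near $\{\rho_k=0\}$. We may therefore fix $\eta$ so small that, at each point of $\Sigma=\bigcup_k\{|\rho_k|\leq\eta\}$,
\begin{equation}\label{wall}
\p\bp f(u,\bar u)\geq C_1+\kappa\qquad\text{for some unit vector }u.
\end{equation}

\vskip .3\baselineskip
\noindent\emph{Step 3. The oscillating perturbation.} Choose a smooth function $\chi:\R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Set
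$$\chi_k=\chi(-\rho_k/\eta)\prod_{j<k}\chi(\rho_j/\eta).$$
Then $\chi_k$ is supported in $\{\rho_k\leq0\}$. At every point at most one $\chi_k$ is nonzero. At a point outside $\Sigma$ we have $\chi_k=1$, where $k$ is the smallest index with $\rho_k<0$.

For small $\delta>0$, define Hermitian metrics
$$h_\delta=h-\delta^2\sum_k\chi_k\,\Phi_k(z_k/\delta),\qquad\tilde h=e^{-f}h_\delta.$$
As $\delta\to0$, the difference $h_\delta-h$ is $O(\delta^2)$ and its first derivatives are $O(\delta)$. In its second derivatives, the only terms that are not $O(\delta)$ are those in which both derivatives fall on $\Phi_k$. Hence \eqref{curv} and \eqref{conf} give, uniformly on $M$,
\begin{equation}\label{expansion}
e^fR^{\tilde h}=R^h+\sum_k\chi_k\,(\p\bp\Phi_k)(z_k/\delta)+\p\bp f\otimes h+O(\delta).
\end{equation}

At a point outside $\Sigma$, take $u$ from (ii) with $y=z_k/\delta$. By \eqref{almostpsh} and \eqref{expansion},
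$$e^fR^{\tilde h}(u,\bar u)\geq\big(\kappa/2-O(\delta)\big)h.$$
At a point of $\Sigma$, take $u$ from \eqref{wall}. By \eqref{lower} and \eqref{expansion},
$$e^fR^{\tilde h}(u,\bar u)\geq\big(\kappa-O(\delta)\big)h.$$
So $\tilde h$ is uniformly RC-positive for small $\delta$.

Finally, $0\leq f\leq a\sum_k(1+\max|\rho_k|)$. Since $a$, and then $\delta$, can be taken arbitrarily small, $\tilde h$ can be made arbitrarily close to $h$ in $C^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The sign of $\Lambda_\om\left(\sq R^h\right)$ depends only on $h$ and the conformal class of $\om$. So $(1)\Leftrightarrow(2)$ is Theorem \ref{thmHYM}. The implication $(2)\Rightarrow(3)$ and the last assertion are Theorem \ref{approx}.

The implication $(3)\Rightarrow(2)$ is known \cite{LZZ25}, and we recall the argument. Suppose that $R^h(u,\bar u)>0$ at $x$. Extend $u$ to a smooth vector field, and add to $u\otimes\bar u$ a small positive-definite tensor. Near $x$, the contraction of the resulting tensor with $R^h$ is positive. This condition is convex in the tensor. A partition of unity thus gives a global positive-definite tensor with the same property, and we let $\om$ be its inverse.
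\end{proof}

\section{Applications}

In this section we prove Corollaries \ref{cor1}, \ref{cor2} and \ref{cor3}.

\begin{proof}[Proof of Corollary \ref{cor1}]
Each Gauduchon metric $\om$ defines a linear form $\deg_\om$ on the real N\'eron--Severi space, that is, a real numerical class of curves. Let $\cG$ be the set of these classes. We recall why $\cG$ is the interior of the movable cone (compare \cite{Tom10}). This is clear for $n=1$, so let $n\geq2$.

Every positive-definite $(n-1,n-1)$-form is the $(n-1)$-st power of a Hermitian metric \cite{Mic82}. Hence $\cG$ is a convex cone. A real divisor class is pseudo-effective if and only if it is nonnegative on $\cG$ \cite{Lam99}. The dual of the pseudo-effective cone is the movable cone \cite{BDPP13}, so this cone is the closure of $\cG$. Being convex, $\cG$ contains the interior of its closure. Conversely, $\deg_\om$ is strictly positive on every nonzero pseudo-effective class, and so it lies in the interior.

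Passing to the saturation of a subsheaf does not decrease its degree. Therefore \eqref{slope} holds if and only if $\deg_\om(\cQ)>0$ for every nonzero torsion-free quotient $\cQ$ of $E$. The first assertion now follows from Theorem \ref{main3}.

An ample bundle admits a metric with $\Lambda_\om\left(\sq R^h\right)>0$ by \cite[Corollary~1.6]{XYY26}. So it is uniformly RC-positive by Theorem \ref{main3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Wu \cite{Wu26} proved that a uniformly weakly RC-positive bundle over a compact K\"ahler manifold satisfies condition (2) of Theorem \ref{main3}. Hence it satisfies (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Qing, Sun and Zhou \cite[Section~6]{QSZ26} proved that the tangent bundle of such a surface satisfies condition (2) of Theorem \ref{main3}. Hence it satisfies (3).
\end{proof}

\end{document}
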